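# A dichotomy for the periods attached to an Igusa zeta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belkale and Brosnan proved that the Laurent coefficients of an Igusa zeta function $I(s)=\int_C f^s\omega$ at the integers are periods. Under the same hypotheses, we prove that these periods span a finite-dimensional $\mathbb Q$-vector space if and only if $I$ is a rational function. Otherwise the coefficients of order at most $S$ span a space of dimension $\gg\sqrt{S/\log S}$. More strongly, every projective variety $V$ over $\mathbb Q$ through the point they define satisfies $(\dim V+1)^2\deg V\gg S/\log S$, which is optimal up to the logarithm. The method also improves the Fischler–Rivoal bound for values of $G$-functions from $\log S$ to $\sqrt{S/\log S}$.

## 1. Introduction

We work in the setting of Belkale and Brosnan [BB]. Let $X$ be a smooth variety over a real number field. Let $f$ be a regular function and $\omega$ a regular form of top degree on $X$, both defined over that field. Let $C\subset X(\mathbb R)$ be a compact semi-algebraic set defined over $\overline{\mathbb Q}\cap\mathbb R$, pre-oriented as in [BB], on which $f\ge0$. Then
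$$I(s)=\int_C f^s\omega$$
extends meromorphically to $\mathbb C$. Write its Laurent expansions as
$$I(s)=\sum_j a_j(s_0)(s-s_0)^j .$$
Throughout, $\mathbb N=\{0,1,2,\dots\}$ and number fields are subfields of $\mathbb C$.

### Previous results

The main theorem of [BB] says that $a_j(s_0)$ is a period in the sense of [KZ] when $s_0\in\mathbb Z$. Bogner and Weinzierl [BW] extended it to Feynman integrals. Motivic refinements were proved for Lauricella functions by Brown and Dupont [BD]. For general algebraic Mellin transforms they were announced by Brown, Dupont, Fresán and Tapušković in 2023. These results give no lower bound for the number of independent periods that occur.

The lower bounds I know of concern the following families.

* For the span of $1,\zeta(3),\zeta(5),\dots,\zeta(S)$, Ball and Rivoal [BR] obtained dimension $\gg\log S$. Fischler [F] improved this to $0.21\sqrt{S/\log S}$. A slightly larger bound is known for the number of irrational values among them [FLSZ].
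* For the polylogarithms $\mathrm{Li}_j(\alpha)$, $j\le S$, Fischler [F] obtained dimension $\gg[K:\mathbb Q]^{-1}\sqrt{S/\log S}$ over $K=\mathbb Q(\alpha)$. Mistiaen [M] extended this to periodic coefficients and to $|\alpha|>1$.
* For the Taylor coefficients of $\int_0^1t^{s-1}F(\alpha t)\,dt$ at the positive integers, with $F$ any non-polynomial $G$-function, Fischler and Rivoal [FR1, FR2] obtained dimension $\gg[K:\mathbb Q]^{-1}\log S$.

### New results

For a nonzero finite-dimensional $\mathbb Q$-subspace $W\subset\mathbb C$, put
$$\kappa(W)=\min\ (\dim V+1)^2\deg V .$$
The minimum is over all tuples $w=(w_0,\dots,w_M)$ whose $\mathbb Q$-span contains $W$, and all integral closed subvarieties $V\subset\mathbb P^M_{\mathbb Q}$ with $[w]\in V(\mathbb C)$. Thus $\kappa$ is nondecreasing in $W$. For every number field $K$,
$$\dim_{\overline{\mathbb Q}}\overline{\mathbb Q}W\ \le\ \kappa(W)\ \le\ [K:\mathbb Q]\,(\dim_KKW)^2. \tag{1}$$
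For the first inequality, a geometric component of $V$ lies in a linear space over $\overline{\mathbb Q}$ of dimension at most $\dim V+\deg V-1$. For the second, let $w$ be a basis of $W$, and let $V$ be the union of the conjugates of the smallest $K$-linear space through $[w]$.

**Theorem 1.** *Fix $\rho\in\mathbb Q$, and let $W_S$ be the $\mathbb Q$-span of the $a_j(s_0)$ with $j\le S$ and $s_0\in\rho+\mathbb N$. Then $W_S$ consists of periods and $\dim W_S=O(S)$. If $I$ is a rational function, $\dim W_S$ is bounded. If $I$ is not a rational function, there is $c=c(I,\rho)>0$ such that the following hold.*

**(a)** *For all $S\ge2$,*
$$\kappa(W_S)\ge \frac{cS}{\log S}.$$
*In particular, the field $\mathbb Q(W_S)$ has degree at least $cS/\log S$ (possibly infinite), and for every number field $K$,*
$$\dim_K KW_S\ \ge\ \sqrt{\frac{cS}{[K:\mathbb Q]\log S}} .$$

**(b)** *If $f$ has no zero on $C$, the factor $\log S$ can be omitted throughout* (a).

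**(c)** *For all but finitely many $s_0\in\rho+\mathbb Z$, the coefficients at the single point $s_0$ span an infinite-dimensional space. More precisely,*
$$\limsup_{S\to\infty}\ \frac{\dim_{\mathbb Q}\langle a_j(s_0):j\le S\rangle}{\sqrt{S/\log S}}>0 .$$

That $W_S$ consists of periods is a routine extension of [BB]. The new content is (a), (b) and (c).

For $I(s)=\int_1^2x^s\,dx$ and $\rho=0$, the space $W_S$ lies in the span of $1,\log2,\dots,(\log 2)^S$. The rational normal curve then gives $\kappa(W_S)\le4S$. So the bound on $\kappa$ has optimal order in (b), and is optimal up to the logarithm in (a).

The proof also gives two results outside the setting of [BB].

**Theorem 2.** *Let $F=\sum A_iz^i$ be a non-polynomial $G$-function that continues holomorphically along the segment $[0,\alpha]$, where $\alpha\in\overline{\mathbb Q}^{\times}$. Put $F_m^{[j]}(z)=\sum_iA_iz^{i+m}/(i+m)^j$, continued along this segment. There is $c=c(F,\alpha)>0$ such that, for every number field $K\ni\alpha$ and every $S\ge3$,*
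$$\dim_K\big\langle F_m^{[j]}(\alpha):m\ge1,\ 1\le j\le S\big\rangle\ge\sqrt{\frac{cS}{[K:\mathbb Q]\log S}} .$$

This replaces the order $\log S$ of [FR1, FR2] by $\sqrt{S/\log S}$.

**Theorem 3.** *We have $\kappa\big(\langle1,\zeta(3),\dots,\zeta(2n+1)\rangle_{\mathbb Q}\big)\gg n/\log n$. In particular,*
$$[\mathbb Q(\zeta(3),\dots,\zeta(2n+1)):\mathbb Q]\gg n/\log n .$$

By (1), this contains Fischler's bound up to the constant. His bound gives only $\sqrt{n/\log n}$ for the degree of this field.

We do not compute the constants, and we do not prove that any specified coefficient is irrational. We also do not claim that the exponent $1/2$ for linear dimension is optimal.

### Method

We construct matrices of linear forms in the Laurent coefficients. At the true values of the coefficients, they are very close to matrices of small rank. Yet they have full rank throughout a fixed neighbourhood of the true values. A height argument converts this into a lower bound for $\kappa$.

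The use of many derivatives, and the denominator estimate in Step 1 of §3, follow ideas in [F]. The rank estimate is a difference analogue of Shidlovskii's lemma. The criterion of §2 is in the spirit of the criteria with multiplicities of Laurent and Roy [LR]. Its induction on dimension is the one familiar from the work of Nesterenko, Philippon and Zhang.

## 2. A determinantal criterion

Vectors carry the Euclidean norm and matrices the operator norm.

**Lemma 4.** *Let $k$ be a totally imaginary number field of degree $d$. Let $V\subset\mathbb P^M_k$ be integral of dimension $t$. Let $w$ be a unit vector with $[w]\in V(\mathbb C)$, and let $U$ be a neighbourhood of $[w]$ in $\mathbb P^M(\mathbb C)$. There is a constant $H_0$ with the following property.*

*Let $B$ be a matrix of linear forms over $\mathcal O_k$ with $D$ columns. Let $H\ge H_0$ and $E\ge0$, and suppose that:*

1. *$\|B^\tau(z)\|\le e^H|z|$ for all $z\in\mathbb C^{M+1}$ and all embeddings $\tau:k\to\mathbb C$;*
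2. *$B(z)$ has rank $D$ whenever $[z]\in U$;*
3. *$\|B(w)-B_0\|\le e^{H-E}$ for some complex matrix $B_0$ of rank at most $D/(2t+2)$.*

*Then $E\le5d(t+1)(\deg V)H$.*

We use standard facts of arithmetic intersection theory [BGS, §3.2]. Let $\mathrm{ht}_0$ be the height attached to $\mathcal O(1)$ on $\mathbb P^M_{\mathcal O_k}$ with the Fubini–Study metric, and let $\eta_0$ be its curvature form. The height of a subvariety of $\mathbb P^M_k$ means that of its Zariski closure, and $\mathrm{ht}_0\ge0$.

Let $\psi_\tau$ be smooth real functions on $\mathbb P^M(\mathbb C)$, compatible with complex conjugation. They define another metric, in which a form $P$ of degree $D$ has norm
$$\|P\|_\tau=|P^\tau(z)|\big/\big(|z|e^{\psi_\tau(z)}\big)^D .$$
Write $\eta_\tau$ for its curvature forms and $\mathrm{ht}$ for its height. If $Z\subset\mathbb P^M_k$ is integral of dimension $u$, then
$$\mathrm{ht}(Z)=\mathrm{ht}_0(Z)+\sum_\tau\sum_{i=0}^u\int_{Z_\tau}\psi_\tau\,\eta_\tau^i\,\eta_0^{u-i}. \tag{2}$$
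If $P$ has coefficients in $\mathcal O_k$ and does not vanish identically on $Z$, then
$$D\,\mathrm{ht}(Z)\ge\mathrm{ht}(Z\cdot\operatorname{div}P)-\sum_\tau\int_{Z_\tau}\log\|P\|_\tau\ \eta_\tau^u. \tag{3}$$
Here $Z\cdot\operatorname{div}P$ is the intersection cycle over $k$, which is zero if $u=0$. We have dropped the vertical components, whose heights are nonnegative.

*Proof of Lemma 4.* Write $z=z_0w+z^\perp$ with $z^\perp\perp w$, and put
$$|z|_E^2=e^{-2E}|z_0|^2+|z^\perp|^2,\qquad \varphi=\log\frac{|z|_E}{|z|}\le0,\qquad\lambda=1-\frac1{2t+2}.$$
Note that $\lambda^{t+1}\ge1/2$. Take $\psi_\tau=\lambda\varphi$ at the given embedding, $\psi_\tau(z)=\lambda\varphi(\bar z)$ at its conjugate, and $\psi_\tau=0$ elsewhere. At the given embedding the curvature is $\lambda\eta_E+(1-\lambda)\eta_0$, where $\eta_E$ is the Fubini–Study form of $|\cdot|_E$. In particular, all the curvature forms are positive.

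Since $|z|_E\ge|z^\perp|$, we can choose $H_0\ge1$, independently of $E$, so that $\varphi\ge-H_0$ outside $U$.

*The maximal minors are small.* Conditions 1 and 3 give
$$\|B(z)-z_0B_0\|\le e^{H-E}|z_0|+e^H|z^\perp|\le2e^H|z|_E .$$
So at least $\lambda D$ of the $D$ singular values of $B(z)$ are at most $2e^H|z|_E$, and all are at most $e^H|z|$. Every $D\times D$ minor $P$ of $B$ therefore satisfies
$$|P(z)|\le(2e^H)^D|z|^{(1-\lambda)D}|z|_E^{\lambda D}.$$
Using condition 1 at the other embeddings, we get $\|P\|_\tau\le e^{2HD}$ for every $\tau$.

*Lower bound for heights.* We claim that every integral $Z$ of dimension $u$ satisfies
$$\mathrm{ht}(Z)\ge-2d(u+1)(\deg Z)H. \tag{4}$$
If all maximal minors vanish on $Z$, then $Z(\mathbb C)$ misses $U$ by condition 2. In that case (2) gives $\mathrm{ht}(Z)\ge-2(u+1)(\deg Z)H_0$. Otherwise, choose a minor $P$ that does not vanish identically on $Z$. By (3) and induction on $u$,
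$$D\,\mathrm{ht}(Z)\ge-2du\,D(\deg Z)H-2dD(\deg Z)H .$$
This proves (4).

*Upper bound for $\mathrm{ht}(V)$.* All the integrals in (2) are nonpositive. Keeping only those with $i=t$ gives
$$\mathrm{ht}(V)\le\mathrm{ht}_0(V)+2\lambda^{t+1}\int_{V(\mathbb C)}\varphi\,\eta_E^t\le\mathrm{ht}_0(V)+\int_{V(\mathbb C)}\varphi\,\eta_E^t .$$
Use the affine chart $z=w+e^{-E}v$ with $v\perp w$. In it, $V$ passes through $0$, and
$$\eta_E=dd^c\log(1+|v|^2),\qquad\varphi\le-E+\tfrac12\log(1+|v|^2).$$
By Stokes' formula and Lelong's lower bound for the volume of an analytic set through the centre of a ball,
$$\int_{V\cap\{|v|\le R\}}\eta_E^t=(1+R^2)^{-t}\int_{V\cap\{|v|\le R\}}(dd^c|v|^2)^t\ge\Big(\frac{R^2}{1+R^2}\Big)^t .$$
For $R^2=2t+1$, the right side is $\lambda^t\ge1/2$. Since $\varphi\le0$ everywhere,
$$\mathrm{ht}(V)\le\mathrm{ht}_0(V)-\tfrac12E+\tfrac14\log(2t+2).$$
Compare this with (4) for $Z=V$, and take $H_0\ge2\,\mathrm{ht}_0(V)+\frac12\log(2t+2)$. ∎

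## 3. Solutions of difference systems

Say that a finite family in a number field has *size at most $H$* if there is a positive integer $\delta\le e^H$ such that, for each member $x$, the number $\delta x$ is an algebraic integer whose conjugates have modulus at most $e^H$.

Let $k$ be a number field and $A\in GL_r(k(s))$. Let $y=(y_1,\dots,y_r)^{\mathsf T}$ be meromorphic on $\mathbb C$, with
$$y(s+1)=A(s)y(s).$$
Put $T_m(s)=A(s+m-1)\cdots A(s)$, so that $y(s+m)=T_m(s)y(s)$. Consider three conditions.

**(A)** There is a product $b$ of linear polynomials in $\mathbb Z[s]$, with no zero in $\mathbb N$, such that $bA$ is polynomial. The matrix $A(m)$ is invertible for all $m\in\mathbb N$. The family of entries of the $T_m(u)$, for $m,u\in\mathbb N$ with $m+u\le N$, has size $O(N)$.

**(B)** On the strip $0\le\operatorname{Re}s\le1$, the function $y$ is holomorphic and $|y(s)|\le e^{O(1+|s|)}$.

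**(C)** No nontrivial finite relation $\sum_pR_p(m)y_1^{(p)}(m)=0$, with $R_p\in\mathbb C[s]$, holds for all large integers $m$.

**Theorem 5.** *Assume* (A), (B) *and* (C). *Let $W'_S$ be the $\mathbb Q$-span of the $y_i^{(j)}(0)$ with $1\le i\le r$ and $0\le j\le S$. Then $\kappa(W'_S)\gg S/\log S$. If $y_1$ is entire of exponential type, then $\kappa(W'_S)\gg S$.*

*Proof.* Enlarge $k$ so that it is totally imaginary. Implied constants depend only on $k,A,b,y$, unless a subscript indicates otherwise. Let $\gamma\ge1$ be an integer bounding the degrees of $b$ and of the entries of $bA$. For large $S$, put
$$g=3\gamma+1,\qquad h=\Big\lfloor\frac S{rg+2}\Big\rfloor,\qquad J=rgh+1 .$$
Then $h\gg S$ and $h+J\le S$.

Fix $S$, and fix $w$ and $V$ as in the definition of $\kappa(W'_S)$. Put $t=\dim V$. The integer $n$ below tends to infinity with all these data fixed.

### Step 1. The matrix and its size

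Put
$$Q(s)=(3n)!^{-\deg b}\prod_{i=1}^{3n}b(s-i),\qquad\Psi_l(s)=\binom sl Q(s)\,y_1(s)\quad(0\le l<n).$$
For $0\le m\le3n$, let $G_{l,m}(\varepsilon)$ be the first row of $\binom{m+\varepsilon}{l}Q(m+\varepsilon)T_m(\varepsilon)$. Then
$$\Psi_l(m+\varepsilon)=G_{l,m}(\varepsilon)\,y(\varepsilon). \tag{5}$$
The polynomial $Q(m+\varepsilon)$ is divisible by $b(\varepsilon)b(\varepsilon+1)\cdots b(\varepsilon+m-1)$. Hence the entries of $G_{l,m}$ are polynomials of degree at most $gn$.

The values of all these polynomials at $\varepsilon=0,1,\dots,gn$ form a family of size $O(n)$. For the binomial factor this is clear, and for $T_m$ it is (A). A linear factor $b_1s+b_0$ of $b$ contributes a product of $3n$ consecutive terms of an integer arithmetic progression, each $O(n)$, divided by $(3n)!$. This quotient has modulus at most $e^{O(n)}$, and its denominator divides $b_1^{3n}$.

Newton interpolation now gives
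$$G_{l,m}(\varepsilon)=\sum_{u=0}^{gn}G_{l,m,u}\binom\varepsilon u, \tag{6}$$
where the family of entries of all the $G_{l,m,u}$ has size $O(n)$.

The coefficient of $\varepsilon^j$ in $\binom\varepsilon u$ has modulus at most $1$. It is a signed sum of reciprocals of products of $j$ distinct integers in $[1,u]$. For $j\le S$ and $u\le gn$, such a product has $\ell$-adic valuation at most $\sum_{\nu\ge1}\min(S,\lfloor gn/\ell^\nu\rfloor)$ for every prime $\ell$. It therefore divides
$$\prod_{i=1}^S\operatorname{lcm}\big(1,\dots,\lfloor gn/i\rfloor\big).$$
By Chebyshev's estimate, this integer is $e^{O(n\log S)}$. So the coefficients of $\varepsilon^0,\dots,\varepsilon^S$ in all the $G_{l,m}$ form a family of size $O(n\log S)$. Let $\delta$ be a corresponding common denominator.

Identify $\mathbb C^{r(S+1)}$ with the space of columns $x(\varepsilon)$ of $r$ polynomials of degree at most $S$. Define a matrix $B(x)$ by
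$$B(x)_{(m,j),(p,l)}=\delta\,\partial_\varepsilon^{\,p+j}\big(G_{l,m}(\varepsilon)x(\varepsilon)\big)\Big|_{\varepsilon=0}.$$
The rows are indexed by $n\le m<2n$ and $0\le j<J$. The columns are indexed by $0\le p<h$ and $0\le l<n$, so there are $D=hn$ of them.

The entries are linear forms in $x$ over $\mathcal O_k$. For $n$ large in terms of $S$, and for every embedding $\tau$,
$$\|B^\tau(x)\|\le e^{O(n\log S)}|x|. \tag{7}$$
Let $\xi$ be the Taylor polynomial of $y$ of order $S$ at $0$. By (5), the entries of $B(\xi)$ are $\delta\,\Psi_l^{(p+j)}(m)$.

### Step 2. Full rank on a fixed neighbourhood of $\xi$

For $m\in\mathbb N$, put $x_m(\varepsilon)=T_m(\varepsilon)x(\varepsilon)\in\mathbb C[[\varepsilon]]^r$, and let $\phi_m(\varepsilon)$ be its first coordinate.

Germs at infinity of complex sequences form a vector space over $\mathbb C(s)$. Let $\Omega$ be the set of $x$ for which the $h$ germs $m\mapsto\phi_m^{(p)}(0)$, $0\le p<h$, are linearly independent over $\mathbb C(s)$.

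These germs depend $\mathbb C$-linearly on $x$, so they all lie in one finite-dimensional $\mathbb C(s)$-space. In a basis of that space, independence means that some minor is nonzero. Each minor is a polynomial in $x$ with coefficients in $\mathbb C(s)$. Hence $\Omega$ is an open cone. It does not depend on $n$, and it contains $\xi$ by (C).

**Claim.** *For $n$ large in terms of $S$, the matrix $B(x)$ has rank $D$ for every $x\in\Omega$.*

Suppose that $x\in\Omega$ and the columns of $B(x)$ are dependent. By Leibniz's rule, there are polynomials $R_0,\dots,R_{h-1}$ of degree at most $gn$ such that
$$\sum_{p<h}R_p(m+\varepsilon)\,\phi_m^{(p)}(\varepsilon)\equiv0\pmod{\varepsilon^J}\qquad(n\le m<2n). \tag{8}$$
They are not all zero: for the largest $p$ occurring in the dependence, $R_p$ is a nonzero multiple of $Q$.

Stack $x_m,x_m',\dots,x_m^{(h-1)}$ into a column $Y_m(\varepsilon)$ of length $rh$. Then
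$$Y_{m+1}(\varepsilon)=\mathbf A(m+\varepsilon)Y_m(\varepsilon),$$
where $\mathbf A$ is block lower triangular with blocks $\binom pqA^{(p-q)}$. It is regular and invertible at each point of $\mathbb N$. Write the left side of (8) as $R(m+\varepsilon)Y_m(\varepsilon)$, with $R\in\mathbb C[s]^{rh}$ a nonzero row.

On rows $P\in\mathbb C(s)^{rh}$, define the semilinear bijection $(\sigma P)(s)=P(s+1)\mathbf A(s)$. It satisfies
$$(\sigma P)(m+\varepsilon)\,Y_m(\varepsilon)=P(m+1+\varepsilon)\,Y_{m+1}(\varepsilon). \tag{9}$$
Let $\mathcal M$ be the $\mathbb C(s)$-span of $R,\sigma R,\sigma^2R,\dots$, and let $r'\le rh$ be its dimension. Then $R,\dots,\sigma^{r'-1}R$ is a basis of $\mathcal M$, and $\sigma\mathcal M=\mathcal M$.

For $m\in\mathbb N$, let $\mathcal M_m$ be the set of elements of $\mathcal M$ that are regular at $m$. It is free of rank $r'$ over the local ring $\mathbb C[s]_{(s-m)}$, and $\sigma$ maps $\mathcal M_{m+1}$ bijectively onto $\mathcal M_m$. By (9), the property
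$$P(m)Y_m(0)=0\quad\text{for all }P\in\mathcal M_m$$
holds either for every $m\in\mathbb N$ or for none. If it held for every $m$, taking $P=R$ would contradict $x\in\Omega$. So it holds for none.

Let $\mathbf R$ be the matrix with rows $R,\dots,\sigma^{r'-1}R$, and let $n\le m\le2n-rh$. By (8) and (9),
$$\mathbf R(m+\varepsilon)Y_m(\varepsilon)\equiv0\pmod{\varepsilon^J}.$$
Write $\mathbf R=\Gamma\mathbf P$, where the rows of $\mathbf P$ are a basis of $\mathcal M_m$ and $\Gamma$ is a square matrix regular at $m$. By the previous paragraph, some entry of $\mathbf P(m+\varepsilon)Y_m(\varepsilon)$ is a unit in $\mathbb C[[\varepsilon]]$. Multiplying the congruence by the adjugate of $\Gamma$ shows that $\det\Gamma$ vanishes to order at least $J$ at $m$. Hence so does every maximal minor of $\mathbf R$.

Some maximal minor of $\mathbf R$ is nonzero. Since $\sigma^iR=R(s+i)\mathbf A(s+i-1)\cdots\mathbf A(s)$, the numerator of this minor has degree at most $rhgn+O_S(1)$, uniformly in $x$ and $R$. Counting its zeros gives
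$$(rgh+1)(n-rh)\le rghn+O_S(1).$$
This is false for large $n$, which proves the claim.

### Step 3. Approximation of $B(\xi)$ by a matrix of small rank

We have $\big|\binom\varepsilon u\big|\le2^{u+|\varepsilon|}$. So (5), (6) and (B) show that $\Psi_l$ is holomorphic and bounded by $e^{O(n)}$ on the disc $|s-3n/2|\le3n/2$.

Put $N=\lfloor D/(2t+2)\rfloor$. Let $\widetilde\Psi_l$ be the Taylor polynomial of $\Psi_l$ of degree less than $N$ at $3n/2$. Then
$$|\Psi_l-\widetilde\Psi_l|\le e^{O(n)}2^{-N}\qquad\text{on }|s-3n/2|\le3n/4. \tag{10}$$
For $n\ge4$, this smaller disc contains the unit disc about each $m\in[n,2n]$.

Let $B_0$ be the matrix with entries $\delta\,\widetilde\Psi_l^{(p+j)}(m)$. Its columns are the images of the polynomials $\widetilde\Psi_l^{(p)}$, of degree less than $N$, under a single linear map. So $\operatorname{rank}B_0\le N$. For $n$ large in terms of $S$, Cauchy's inequalities give
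$$\|B(\xi)-B_0\|\le e^{O(n\log S)}2^{-N}. \tag{11}$$

### Step 4. Conclusion

There is an integer matrix $\Lambda$ such that $\Lambda w$ is a nonzero multiple of $\xi$. Normalise $w$ to be a unit vector. We apply Lemma 4 to a component of $V_k$ through $[w]$, the neighbourhood $U=\{[z]:\Lambda z\in\Omega\}$, and the matrix $z\mapsto B(\Lambda z)$.

The constants coming from $\Lambda$ and $w$ do not depend on $n$. So (7), the claim and (11) verify the hypotheses for large $n$, with
$$H=c_1n\log S,\qquad E=N\log2 .$$
Here $c_1$ is independent of $S$, $w$ and $V$. Divide the conclusion of Lemma 4 by $n$ and let $n\to\infty$:
$$\frac{h\log2}{2t+2}\le5[k:\mathbb Q]\,(t+1)(\deg V)\,c_1\log S .$$
Thus $(t+1)^2\deg V\gg S/\log S$.

Now suppose that $y_1$ is entire of exponential type. We may assume $(t+1)^2\le S$, so that $N\gg n\sqrt S$. Put $R=S^{1/4}$. Directly from its definition, $|\Psi_l|\le e^{O(Rn)}$ on $|s-3n/2|\le Rn$.

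The right side of (10) can therefore be replaced by $e^{O(Rn)}R^{-N}$, which is at most $R^{-N/2}$ for large $S$. So we may take $E=\frac18N\log S$ with the same $H$. This gives $(t+1)^2\deg V\gg S$. ∎

## 4. Admissible functions

A *$G$-function* is a power series over a number field that satisfies a nonzero linear differential equation over $\overline{\mathbb Q}(z)$ and whose first $N$ coefficients have size $O(N)$. A *$G$-operator* is a nonzero element of $\overline{\mathbb Q}(z)[d/dz]$ satisfying Galochkin's condition. We use only the following known properties; see [A1, Chapters IV–VI] and [A2, §3].

* **(G1)** (André, Chudnovsky, Katz.) The minimal operator of a $G$-function is a $G$-operator. A $G$-operator is Fuchsian with rational exponents, and its solutions in $\overline{\mathbb Q}[[z]]$ are $G$-functions.
* **(G2)** Nonzero rational functions and $d/dz$ are $G$-operators. The class is stable under products, under $z\mapsto1/z$, and under conjugation by $z^\rho$ for $\rho\in\mathbb Q$. Any two $G$-operators have a common left multiple that is a $G$-operator.
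* **(G3)** Geometric differential operators are $G$-operators [A1, Chapter II and Appendix to Chapter V]. These are the operators whose connection is an iterated extension of subquotients of Gauss–Manin connections of smooth projective varieties over $\overline{\mathbb Q}(z)$.

By (G1) and (G2), a series in $\mathbb C[[z]]$ is annihilated by a $G$-operator if and only if it is a $\mathbb C$-linear combination of $G$-functions.

We also use Carlson's theorem in the following form. Suppose a function is holomorphic on a right half-plane, is $O((1+|s|)^ce^{c\operatorname{Re}s})$ there for some $c$, and vanishes at all large integers. Then it is zero.

**Definition.** A function $I$ is *admissible* if it is holomorphic and $O(e^{c\operatorname{Re}s})$ on a right half-plane, for some $c$, and if $\sum_{m\ge m_1}I(m)z^m$ is annihilated by a $G$-operator for large $m_1$.

**Lemma 6.** *Let $I\ne0$ be admissible, and put $\theta=z\,d/dz$.*

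1. *There are a number field $k$, an integer $r\ge1$ and polynomials $q_0,\dots,q_r\in k[s]$, with $q_0q_r\neq0$, such that*
$$\sum_{i=0}^rq_i(s)I(s+i)=0. \tag{12}$$
*Moreover $\deg q_i\le\deg q_0=\deg q_r=:\mu$, the roots of $q_0q_r$ are rational, and $L=\sum q_i(\theta)z^{-i}$ is a $G$-operator. In particular, $I$ is meromorphic on $\mathbb C$ and its poles are rational.*
2. *The function $I(\rho+ds)$ is admissible for all $\rho\in\mathbb Q$ and all integers $d\ge1$.*

*Proof.* Multiply an annihilating $G$-operator on the left by a rational function to put it in the form $L$, with $q_0q_r\ne0$. Up to a sign and an integer translation of the variable, $q_r$ and $q_0$ are its indicial polynomials at $0$ and $\infty$. So (G1) gives the assertions on degrees and roots.

Comparing coefficients gives (12) at all large integers, and Carlson's theorem gives it identically. As $I\ne0$, we have $r\ge1$.

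The $G$-operator $z^{-\rho}Lz^\rho=\sum q_i(\theta+\rho)z^{-i}$ sends $\sum_{m\ge m_1}I(m+\rho)z^m$ to a Laurent polynomial. By (G2), $I(s+\rho)$ is admissible. Finally, if $\sum u_mz^m$ is a $G$-function, then so is $\sum u_{dm}z^m$. This handles the dilation. ∎

**Theorem 7.** *Apart from the assertion about periods, Theorem 1 holds for every admissible function $I$. In* (b), *the hypothesis is replaced by the condition that $I$ is entire of exponential type.*

*Proof.* We may assume $I\ne0$. Since $\kappa\ge1$, it suffices to prove the lower bounds for large $S$.

Replace $I(s)$ by $I(s+\rho+m_0)$ for a large integer $m_0$, and translate (12) accordingly. Now $I$ is holomorphic and satisfies its growth bound on $\operatorname{Re}s>-1$, and the roots of $q_0q_r$ are negative. The space $W_S$ is spanned by the coefficients of order at most $S$ at the integers $\ge-m_0$.

Put $y=(I(s),\dots,I(s+r-1))^{\mathsf T}$, and let $A$ be the companion matrix of (12). Let $\chi_i$ be the coefficient of $s^\mu$ in $q_i$, and put $\chi(z)=\sum\chi_iz^i$. Note that $\chi_0\chi_r\ne0$.

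**Upper bounds.** For $m\ge0$, the matrix $T_m(\varepsilon)$ is regular at $0$. Since $q_0A^{-1}$ is polynomial, the matrix expressing $y(m+\varepsilon)$ in terms of $y(\varepsilon)$ for $m<0$ has a pole of order at most $\mu$ at $0$. Hence
$$W'_S\subset W_S\subset k\,W'_{S+\mu}, \tag{13}$$
and $\dim W_S=O(S)$.

If $I$ is rational, it has a denominator in $\mathbb Q[s]$, because its poles are rational. Every $W_S$ then lies in the span of the coefficients of the numerator.

From now on, $I$ is not rational.

**Conditions (A) and (B).** Condition (B) follows from the growth bound. For (A), take for $b$ a suitable scalar multiple of $q_r$. The matrices $A(m)$, $m\in\mathbb N$, are invertible because $q_0(m)\neq0$.

Let $(u_m)_{m\ge0}$ be any $k$-valued solution of the recurrence (12). Then $\sum u_mz^m$ is annihilated by the $G$-operator $(d/dz)^rz^rL$, so it is a $G$-function. Thus the entries of the $T_m(0)$, $m\le N$, have size $O(N)$.

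Next, $\det A=\pm q_0/q_r$. In terms of Pochhammer symbols,
$$\frac1{\det T_m(0)}=\beta^m\prod_{i=1}^\mu\frac{(\beta_i)_m}{(\beta_i')_m},\qquad\beta\in k^\times,\quad\beta_i,\beta_i'\in\mathbb Q_{>0}.$$
By Siegel's classical result, these are the coefficients of a hypergeometric $G$-function. So the entries of the $T_m(0)^{-1}$, $m\le N$, also have size $O(N)$. The identity $T_m(u)=T_{m+u}(0)T_u(0)^{-1}$ now gives (A).

**Proof of (a) and (b).** If (C) holds, both follow from Theorem 5, (13) and (1).

Suppose that (C) fails. By Cauchy's inequalities and Carlson's theorem, $I$ satisfies a nonzero linear differential equation over $\mathbb C(s)$. We use a theorem of Schäfke and Singer [SS, Corollary 5], due to Bézivin and Gramain for entire functions: a meromorphic function on $\mathbb C$ satisfying both a linear differential equation and a linear difference equation for $s\mapsto s+1$, over $\mathbb C(s)$, is a finite sum of rational functions times exponentials. Thus
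$$I(s)=\sum_iR_i(s)e^{\alpha_is},$$
with distinct $\alpha_i\in\mathbb C$ and nonzero $R_i\in\mathbb C(s)$. As $I$ is not rational, we may assume $\alpha_1\ne0$.

The exponentials are linearly independent over $\mathbb C(s)$, so each term satisfies (12). Letting $s\to\infty$ shows that $\lambda_i=e^{\alpha_i}$ is a root of $\chi$, hence algebraic. Also, the rightmost pole of $R_i$ in any class modulo $\mathbb Z$ is a root of $q_0$. So the poles of $R_i$ are rational, and there is a nonzero $P\in\mathbb Q[s]$ with
$$P(s)I(s)=\sum_iP_i(s)e^{\alpha_is},\qquad 0\ne P_i\in\mathbb C[s].$$

This function and its derivatives grow at most polynomially on the imaginary axis. A differential operator with constant coefficients isolates each $e^{\alpha_is}$. So all the $\alpha_i$ are real, and the $\lambda_i$ are distinct.

Let $\sigma$ denote the shift $s\mapsto s+1$. The operator
$$(\sigma-\lambda_1)^{\deg P_1}\prod_{i\ne1}(\sigma-\lambda_i)^{\deg P_i+1}$$
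has algebraic coefficients and sends $PI$ to $c'e^{\alpha_1s}$ with $c'\ne0$. Taking Taylor coefficients at $0$ gives
$$c',\ c'\alpha_1,\ \dots,\ c'\alpha_1^S\in\overline{\mathbb Q}\,W_S .$$
By the Hermite–Lindemann theorem, $\alpha_1$ is transcendental. So (1) gives $\kappa(W_S)\ge S+1$. This proves (a) and (b) in this case too.

**Proof of (c).** Let $\mathcal N\subset\mathbb C((\varepsilon))$ be the set of series whose coefficients of index at most $S$ span a $\mathbb Q$-space of dimension $o(\sqrt{S/\log S})$. It is a $k(\varepsilon)$-subspace. Let $\bar I_m$ be the class of $I(m+\varepsilon)$ in $\mathbb C((\varepsilon))/\mathcal N$. We must show that $\bar I_m=0$ for only finitely many $m\in\mathbb Z$.

Choose $d\ge1$ divisible by the order of every root of unity that is a quotient of two roots of $\chi$. It suffices to treat one residue class $m_1+d\mathbb Z$.

The function $I(m_1+ds)$ is admissible and not rational. Part (a) and (13), applied to it, show that its expansions at the integers do not all lie in $\mathcal N$. So we may choose the representative $m_1$ with $\bar I_{m_1}\ne0$.

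Apply a $k(\varepsilon)$-linear functional that does not vanish on $\bar I_{m_1}$. We obtain $u_m\in k(\varepsilon)$, for $m\in\mathbb Z$, such that
$$\sum_iq_i(m+\varepsilon)u_{m+i}=0,\qquad u_{m_1}\ne0,$$
and $u_m=0$ whenever $\bar I_m=0$.

Now expand at $\varepsilon=\infty$. The quotients $q_i/q_0$ and $q_i/q_r$ are regular there, so the $u_m$ have poles of bounded order. Write $u_m=\sum_{\nu\ge\nu_0}u_{m,\nu}\varepsilon^{-\nu}$, with $\nu_0$ independent of $m$. We also have
$$\varepsilon^{-\mu}q_i(m+\varepsilon)=\chi_i+\sum_{\nu\ge1}q_{i,\nu}(m)\varepsilon^{-\nu}$$
with polynomials $q_{i,\nu}$. Hence $\sum_i\chi_iu_{m+i,\nu}$ is a combination, with coefficients polynomial in $m$, of the $u_{m+i,\nu'}$ with $\nu'<\nu$. By induction on $\nu$,
$$u_{m,\nu}=\sum_{\chi(\lambda)=0}P_{\lambda,\nu}(m)\lambda^m\qquad(m\in\mathbb Z)$$
for certain polynomials $P_{\lambda,\nu}$.

Choose $\nu$ with $u_{m_1,\nu}\ne0$. Then $l\mapsto u_{m_1+dl,\nu}$ is a nonzero linear recurrence sequence with constant coefficients. By the choice of $d$, no quotient of two distinct characteristic roots is a root of unity. By the Skolem–Mahler–Lech theorem, it has finitely many zeros in $\mathbb Z$. This proves (c). ∎

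## 5. Proofs of the main theorems

### Proof of Theorem 1

Since $C$ is compact, $I$ is holomorphic and $O(e^{c\operatorname{Re}s})$ on $\operatorname{Re}s>0$. Following [BB], consider for small $z$
$$\int_C\frac\omega{1-zf}=\int_C\omega+\sum_{m\ge1}I(m)z^m. \tag{14}$$

After a semi-algebraic triangulation, $C$ is a chain whose boundary lies in a divisor $Y\subset X$ defined over $\overline{\mathbb Q}$. For small $z$ it avoids $Z_z=\{zf=1\}$. It therefore defines a horizontal section of the homology of the pairs $(X\setminus Z_z,\,Y\setminus Z_z)$. So (14) is annihilated by the minimal operator of the class of $\omega/(1-zf)$ in the Gauss–Manin connection on the cohomology of these pairs.

By resolution of singularities and the weight spectral sequence, this connection is an iterated extension of subquotients of Gauss–Manin connections of smooth projective varieties over $\overline{\mathbb Q}(z)$. By (G3), $I$ is admissible. If $f$ has no zero on $C$, then $\log f$ is bounded on $C$, so $I$ is entire of exponential type. Theorem 7 now gives everything except the assertion about periods.

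For that assertion, we follow [BB]. If $s_0>0$ is rational, then
$$j!\,a_j(s_0)=\int_{C\cap\{f>0\}}f^{s_0}(\log f)^j\,\omega,\qquad\log f=\int_0^1\frac{(f-1)\,dt}{1+(f-1)t}.$$
The last integrand has constant sign in $t$. Substituting it $j$ times gives an absolutely convergent integral of a semi-algebraic function, with all data defined over $\overline{\mathbb Q}\cap\mathbb R$. This is a period [KZ, §1.1]. The recurrence (12) has algebraic coefficients, so descending induction gives the assertion for every rational $s_0$. ∎

### Proof of Theorem 2

Put $I(s)=\int_0^1t^{s-1}F(\alpha t)\,dt$. It is bounded on $\operatorname{Re}s\ge1$. Write the minimal operator of $F(\alpha t)$ as $\sum_{i\ge0}t^ip_i(t\,d/dt)$. Integration by parts shows that
$$\sum_ip_i(-s-i)\,I(s+i)\in\mathbb C[s].$$
Hence the $G$-operator $\sum_iz^{-i}p_i(-\theta)$ sends $\sum_{m\ge1}I(m)z^m$ into $\mathbb C[z,z^{-1},(1-z)^{-1}]$. Each element of this ring is annihilated by an operator $(d/dz)^uz^v(1-z)^v$. By (G2), $I$ is admissible.

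The residue of $I$ at $s=-i$ is $A_i\alpha^i$. So $I$ has infinitely many poles and is not rational. Finally, for $m\ge1$ and $j\ge0$,
$$a_j(m)=(-1)^j\alpha^{-m}F_m^{[j+1]}(\alpha).$$
Apply Theorem 7(a) with $\rho=1$, and with $S-1$ in place of $S$. ∎

### Proof of Theorem 3

Let $\psi=\Gamma'/\Gamma$ be the digamma function, and put
$$\Phi(s)=2\psi(\tfrac12)-\psi(\tfrac12+s)-\psi(\tfrac12-s)=2\sum_{j\ge1}(2^{2j+1}-1)\,\zeta(2j+1)\,s^{2j}.$$
Then $\Phi(s+1)-\Phi(s)=-4/(2s+1)$. So $y=(2s-1)(\Phi,1)^{\mathsf T}$ solves the system with
$$A(s)=\frac1{2s-1}\begin{pmatrix}2s+1&-4\\0&2s+1\end{pmatrix},\qquad T_m(u)=\frac{2u+2m-1}{2u-1}\begin{pmatrix}1&-\sum_{i=u}^{u+m-1}\frac4{2i+1}\\0&1\end{pmatrix}.$$
Condition (A) follows from Chebyshev's estimate. Condition (B) follows from Stirling's formula, since the only pole of $\Phi$ in the strip is a simple pole at $1/2$.

If (C) failed, there would be a relation
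$$\sum_{p\le p_0}R_p(m)\,\Phi^{(p)}(m)=R(m)\qquad(m\text{ large})$$
with $R_p,R\in\mathbb C(s)$ and $R_{p_0}=1$. Choose one with $p_0$ minimal, and subtract the relations at $m+1$ and $m$. By minimality, $R_p(s+1)=R_p(s)$ for all $p$, so the $R_p$ are constants. Then
$$R(s+1)-R(s)=-4\sum_{p\le p_0}R_p\,\frac{d^p}{ds^p}\frac1{2s+1}.$$
The right side has exactly one finite pole. But for a rational function $R$, the difference $R(s+1)-R(s)$ has either no finite pole or at least two. So (C) holds.

Since $W'_{2n}=\langle1,\zeta(3),\dots,\zeta(2n+1)\rangle_{\mathbb Q}$, Theorem 5 and (1) finish the proof. ∎
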